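\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cR{\mathcal{R}}

\title[Infinite cycles in three and more dimensions]{Infinite cycles in the interchange process in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The interchange process places a labelled particle at each vertex of a graph and swaps the two ends of every edge at rate one. T\'oth conjectured that on $\Z^d$ with $d\ge 3$ the permutation reached at a large time $\beta$ has infinite cycles. Elboim and Sly proved this for $d\ge 5$.

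We give a short proof that applies to every $d\ge 3$.

We view the cycles as the trails of a uniformly random pairing on an Eulerian directed graph. A determinant identity equates the escape probability of a trail with that of a random walk avoiding the trapped cycles. A Peierls argument on a binary tree of boxes then shows that the trapped cycles do not obstruct this walk.
\end{abstract}

\maketitle

\section{Introduction}

Put one particle at each site of $\Z^d$, and let the edges carry independent Poisson clocks of rate $1$. Each time a clock rings, the particles at the ends of its edge trade places. We write $\pi_t(x)$ for the position at time $t$ of the particle that started at $x$. The family of random permutations $(\pi_t)_{t\ge0}$ is the interchange process, also known as random stirring.

The cycles of $\pi_\beta$ appear in T\'oth's representation of the quantum Heisenberg ferromagnet \cite{toth}, where $\beta$ is the inverse temperature. That work led to the following prediction.

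\begin{conjecture}[T\'oth]
In dimension $2$, all cycles of $\pi_\beta$ are almost surely finite, whatever the value of $\beta$. In dimensions $d\ge3$, infinite cycles are almost surely present once $\beta$ exceeds a finite threshold.
\end{conjecture}

Elboim and Sly \cite{ES} proved the second statement for $d\ge5$. The purpose of this paper is to give a simpler proof of their theorem. The argument also covers $d=3$ and $d=4$, where to our knowledge the result is new.

\begin{mainthm}\label{t:main}
Let $d\ge3$. There is $\beta_0=\beta_0(d)<\infty$ such that, for every $\beta\ge\beta_0$, the permutation $\pi_\beta$ of $\Z^d$ almost surely has infinite cycles.
\end{mainthm}

The proof has three steps. First, we find disjoint sets of $K$ sites, called cells, which can be shuffled without changing the law of $\pi_\beta$. This turns the problem into one about random trails in a directed graph whose vertices are the cells. Second, we show that edges which are well connected to the outside of a large box, in the electrical sense, are unlikely to lie on cycles trapped in the box. Third, we show deterministically that if many edges near the origin are trapped, then somewhere there are many trapped edges that \emph{are} well connected. We find them by approaching the trapped region from outside.

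We never track a cycle over a long time, so no inductive hypothesis on its behaviour and no coupling with Brownian motion is needed. The only random walk estimate used is one lower bound on the heat kernel in a cube.

\subsection{Previous works}

\subsubsection{Long cycles}
Long cycles were first understood on graphs with little geometry, such as the complete graph \cite{schramm} and trees \cite{angel,hammond}; see \cite{KLM} for recent results on trees. On $\Z^d$, the proof in \cite{ES} follows the cycle of the origin as a self-interacting walk and shows by a multiscale induction that it is diffusive. The assumption $d\ge5$ is needed there so that the walk can avoid its past. A related induction was applied to the Lorentz mirror walk in \cite{EGH}.

\subsubsection{The Heisenberg ferromagnet}
The work closest in method to ours is a recent preprint of OpenAI \cite{openai}. It proves spontaneous magnetization for the Heisenberg ferromagnet in $d\ge3$, a model in which each cycle carries a weight $2$. Three ideas that we use in Section~\ref{sec:escape} appear there: expose the cycles that miss a set of marked points, identify the law of the next marked point with that of a Markov walk by means of a determinant, and control the walk by its Dirichlet energy.

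In \cite{openai}, estimates for several points at once come from stable polynomials and an induction on the set of marked points. We do not know an analogue of that stability for the unweighted model. It is replaced here by a sequential exploration, by the cells of Section~\ref{sec:cells}, and by the choice of well connected edges in Section~\ref{sec:boxes}. No result of \cite{ES} or \cite{openai} is used.

\subsubsection{Other tools}
The determinant identity in Lemma~\ref{lem:exit} is a relative of the BEST theorem \cite{best} and of the formula of Alon and Kozma \cite{AK} for the probability of a single cycle. Its proof uses determinant preserving random matrices in the sense of \cite{DLM}. Witnessing a bad event by a binary tree of boxes is a standard device in dependent percolation; see for instance \cite{rath}. Claim~\ref{claim:liggett} is Liggett's comparison inequality \cite[Chapter~VIII]{liggett} with killing added, and the marks in Section~\ref{sec:construction} come from the usual Doeblin splitting.

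\subsection{Extensions and open problems}
For $d\ge5$, the method of \cite{ES} gives more than the existence of infinite cycles. It yields a Brownian approximation of the cycle, and shows that the cycle of the origin is finite with probability roughly $\beta^{-d/2}$. We do not recover these estimates, and it would be interesting to prove them for $d=3,4$. Our value of $\beta_0$ is very large, and the argument says nothing about uniqueness of the transition or about $d=2$.

\subsection{Organization of the paper}
Section~\ref{sec:cells} introduces the cells and reduces Theorem~\ref{t:main} to an estimate for a single block. Section~\ref{sec:escape} contains the escape estimate and Section~\ref{sec:boxes} the deterministic argument. They are combined in Section~\ref{sec:peierls}. The cells are constructed in Section~\ref{sec:construction}.

\section{Cells and trails}\label{sec:cells}

From now on $d\ge3$ and $\pi=\pi_\beta$. Given an integer $\ell$, a \textbf{block} is a set $\ell z+\{0,\dots,\ell-1\}^d$ with $z\in\Z^d$. We call $z$ its index, and two blocks are adjacent if their indices are neighbours.

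Given also integers $K$ and $n$, a \textbf{cell system} is a family of disjoint subsets of $\Z^d$, called \textbf{cells}, with the following properties: each cell has $K$ sites and lies in a block, and each block contains either $n$ cells or none. For sets of cells $A$ and $A'$, let $e(A,A')$ be the number of sites $x$ such that $x$ is in a cell of $A$ and $\pi(x)$ is in a cell of $A'$. The next definition involves a constant $a\in(0,1)$.

\begin{definition}\label{def:regular}
A block $B$ is \textbf{regular} if $B$ and all adjacent blocks contain cells, and
\begin{equation}\label{eq:regular}
e(A,A')\ge aK|A||A'|/n
\end{equation}
whenever $A$ is a set of cells of $B$, $A'$ is a set of cells of a block $B'$ equal or adjacent to $B$, and $|A||A'|\ge an^2/32$.
\end{definition}

\begin{prop}\label{prop:cells}
There is $a=a(d)\in(0,1)$ such that the following holds for all large $K$ and all $\beta$ large in terms of $K$. There are $\ell$, $n$, $p$ and a random cell system, defined jointly with $\pi$, such that:
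\begin{enumerate}
\item Given $\pi$ and the cells, let $\sigma$ permute each cell uniformly and independently, and fix all other sites. Then $\pi\sigma$ has the same law as $\pi$.
\item For every $r\ge1$, any $r$ distinct blocks are all irregular with probability at most $p^r$.
\item For fixed $K$, we have $n\to\infty$ and $p\to0$ as $\beta\to\infty$.
\end{enumerate}
\end{prop}

We prove this in Section~\ref{sec:construction}. Since $\sigma\pi$ is conjugate to $\pi\sigma$, it is enough to find an infinite cycle of $\sigma\pi$.

Define a directed multigraph $\Gamma$ as follows. Its vertices are the cells, together with the singletons $\{x\}$ for $x$ in no cell. Write $[x]$ for the vertex containing $x$. For each site $x$ there is one edge, also called $x$, with tail $[x]$ and head $[\pi(x)]$. A vertex $v$ has $|v|$ incoming and $|v|$ outgoing edges, and $\sigma\pi$ maps the former onto the latter. Given $\pi$ and the cells, these bijections are uniform and independent over the vertices.

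\subsection{Good boxes}
Let $\lambda=300d+1$. For $j\ge0$, a \textbf{$j$-box} is the union of the blocks with index in $\lambda^jw+(-\lambda^j/2,\lambda^j/2)^d$, for some $w\in\Z^d$. Two $j$-boxes are adjacent if their values of $w$ are neighbours. The $0$-boxes are the blocks. As $\lambda$ is odd, a $j$-box with $j\ge1$ is a union of $\lambda^d$ boxes of level $j-1$, its \textbf{children}. Let $\Lambda_j$ be the $j$-box containing the origin.

Fix $J\ge0$ and put $\Lambda=\Lambda_J$. An edge $x$ is \textbf{trapped} if its cycle under $\sigma\pi$ is contained in $\Lambda$. Let $h(v)$ be the number of trapped edges entering the vertex $v$. This is also the number of trapped edges leaving $v$. A block is \textbf{light} if the sum of $h$ over its cells is at most $aKn/8$.

\begin{definition}
A block is \textbf{good} if it is disjoint from $\Lambda$, or if it is regular and light. For $j\ge1$, a $j$-box is good if at most one of its children is not good. A box that is not good is \textbf{bad}.
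\end{definition}

Every good block is light. Boxes disjoint from $\Lambda$ are good, and so is $\Lambda_j$ for $j>J$.

\begin{thm}\label{t:good}
One can choose $K$ and $\beta_0$, depending only on $d$, so that $\P(\Lambda_0\text{ is bad})\le1/2$ for all $\beta\ge\beta_0$ and all $J$.
\end{thm}

The main theorem follows at once.

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $\Lambda_0$ is good, then its cells contain $Kn$ sites, of which at most $Kn/8$ are trapped. So with probability at least $1/2$, some cycle of $\sigma\pi$ meets $\Lambda_0$ and leaves $\Lambda_J$. These events decrease with $J$, and $\Lambda_0$ is finite. Hence $\sigma\pi$ has an infinite cycle with probability at least $1/2$, and by Proposition~\ref{prop:cells}(1) so does $\pi$. This event is translation invariant and the clocks are i.i.d., so it has probability one.
\end{proof}

\subsection{Potentials}
A \textbf{potential} is a real function $u$ on the vertices of $\Gamma$ that vanishes on all vertices outside $\Lambda$. Its energy in a set $U\subseteq\Z^d$ is
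\[
\cE_U(u)=\frac1{Kn}\sum_{\substack{x\text{ not trapped}\\ x,\,\pi(x)\in U}}\big(u([\pi(x)])-u([x])\big)^2,
\]
and we write $\cE(u)$ when $U=\Z^d$. Note that trapped edges do not contribute.

\subsection{Constant policy}
The letters $C$ and $c$ stand for positive constants whose values may vary from line to line. These constants, as well as $a$, $\lambda$ and the constants $b$ and $C_0$ introduced below, depend on $d$ alone. In particular they do not depend on $K$, $\beta$ or $J$.

\section{The escape estimate}\label{sec:escape}

In this section $\pi$ and the cells are fixed, and only $\sigma$ is random. The main result is the following.

\begin{prop}\label{prop:escape}
Let $X$ be a finite set of edges of $\Gamma$, let $s>0$ and let $\epsilon\in(0,1)$. The probability that both of the following hold is at most $\epsilon^s$.
\begin{enumerate}
\item All edges of $X$ are trapped.
\item Every potential $u$ with $\cE(u)\le|X|/(Kn)$ is at most $\epsilon$ at the heads of at least $s$ edges of $X$.
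\end{enumerate}
\end{prop}

The proof rests on an exact formula. A \textbf{network} is a finite directed multigraph with two distinguished vertices $o$ and $\dagger$, in which each vertex $v$ has the same in-degree and out-degree, denoted $\deg(v)$. The vertices other than $o$ and $\dagger$ are called inner. We write $f^-$ and $f^+$ for the tail and head of an edge $f$.

A \textbf{pairing} is a choice, at each inner vertex, of a bijection from the incoming to the outgoing edges. It splits the edges into \textbf{loops}, which are closed trails through inner vertices, and \textbf{arcs}, which start and end in $\{o,\dagger\}$. A pairing is \textbf{loopless} if it has only arcs.

\begin{lem}\label{lem:exit}
Suppose that a network has a loopless pairing. Then there is a function $u$ on its vertices, with $u(o)=0$ and $u(\dagger)=1$, such that
\begin{equation}\label{eq:energy}
\sum_{f:\,f^-\ne\dagger}\big(u(f^+)-u(f^-)\big)^2\le\deg(\dagger)
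\end{equation}
and the following holds for every edge $e$ leaving $\dagger$. In a uniformly chosen loopless pairing, the arc that begins with $e$ ends at $\dagger$ with probability $u(e^+)$.
\end{lem}

\begin{proof}
Choose a pairing uniformly among all pairings. Let $M$ be the matrix indexed by the edges in which $M_{fg}=1$ if $g$ follows $f$, and $M_{fg}=0$ otherwise. The rows of edges entering $o$ or $\dagger$ are zero. Put $\bar M=\E M$. We claim that for every fixed matrix $N$,
\begin{equation}\label{eq:det}
\E\det(N-M)=\det(N-\bar M).
\end{equation}
Indeed, $M=\sum_vM_v$, where the $M_v$ are independent and $M_v$ is a uniform permutation matrix on the incoming and outgoing edges of the inner vertex $v$. It suffices to average one $M_v$ at a time. Now $\det(N-M_v)$ is an affine combination of the minors of $M_v$, with coefficients depending only on $N$. A minor of order at least two has mean zero, because exchanging two rows of the permutation matrix preserves its law. The same minor of $\E M_v$ is zero, because $\E M_v$ has rank at most one. This proves \eqref{eq:det}.

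Let $H$ be a $0$-$1$ matrix with at most one $1$ in each row, viewed as a partially defined map. If the map has no cycle, then $H$ is nilpotent and $\det(I-H)=1$. If it has a cycle, then the indicator of the cycle is a fixed row vector of $H$ and $\det(I-H)=0$. Taking $H=M$ and using \eqref{eq:det}, we get
\[
\P(\text{loopless})=\det(I-\bar M)>0.
\]
Next let $F$ be the set of edges entering $\dagger$, and take $H=M+\mathbf 1_F\mathbf 1_e^{\mathsf T}$, which in addition sends every edge of $F$ to $e$. Setting $w=(I-\bar M)^{-1}\mathbf 1_F$, we get
\[
\P(\text{loopless, and the arc of $e$ ends at $o$})=\det\big(I-\bar M-\mathbf 1_F\mathbf 1_e^{\mathsf T}\big)=\det(I-\bar M)\,\big(1-w(e)\big).
\]
Thus, given that the pairing is loopless, the arc of $e$ ends at $\dagger$ with probability $w(e)$.

The equation $w=\mathbf 1_F+\bar Mw$ shows that $w(f)=u(f^+)$ for a function $u$ with $u(o)=0$ and $u(\dagger)=1$ that satisfies $\deg(v)u(v)=\sum_{f^-=v}u(f^+)$ at every inner vertex $v$. (At isolated inner vertices put $u=0$.) Therefore, for every $v\ne\dagger$, including $v=o$,
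\[
\sum_{f^-=v}\big(u(f^+)-u(f^-)\big)^2=\sum_{f^-=v}\big(u(f^+)^2-u(f^-)^2\big).
\]
The sum of $u(f^+)^2-u(f^-)^2$ over all edges is zero, since in-degrees equal out-degrees. So the left side of \eqref{eq:energy} equals $\sum_{f^-=\dagger}(1-u(f^+)^2)\le\deg(\dagger)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:escape}]
Replacing $s$ by $\lceil s\rceil$, we may assume that $s$ is an integer. We may also assume that both ends of every edge of $X$ lie in $\Lambda$, as otherwise (1) fails.

Build a network from $\Gamma$ as follows. Discard the edges with both ends outside $\Lambda$, and merge the vertices outside $\Lambda$ into one vertex $o$. Then cut each edge of $X$ into two halves, one from its tail to a new vertex $\dagger$ and one from $\dagger$ to its head. The permutation $\sigma\pi$ induces a uniform pairing of this network.

Reveal all the loops and delete their edges. Conditionally on them, what remains is a network with a uniform loopless pairing. Now run up to $s$ rounds. In each round, let $u$ be the function given by Lemma~\ref{lem:exit} for the current network.
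\begin{itemize}
\item If no edge $e$ leaving $\dagger$ has $u(e^+)\le\epsilon$, the round fails.
\item Otherwise, take the first such edge in a fixed order and reveal its arc. If the arc ends at $o$, the round fails. If it ends at $\dagger$, the round succeeds and we delete the arc.
\end{itemize}
We stop at the first failure. After a success we again have a network, and its pairing is conditionally uniform among the loopless ones. By Lemma~\ref{lem:exit}, each round succeeds with conditional probability at most $\epsilon$. So all $s$ rounds succeed with probability at most $\epsilon^s$.

It remains to check that no round fails when (1) and (2) hold. By (1), every arc starting at $\dagger$ ends at $\dagger$, and consists of trapped edges and halves of trapped edges. The loops also consist of trapped edges. Hence, in every round, each untrapped edge with an end in $\Lambda$ is still present and uncut. By \eqref{eq:energy}, the current function $u$ defines a potential with $\cE(u)\le|X|/(Kn)$. By (2), it is at most $\epsilon$ at the heads of $s$ edges of $X$. Each earlier round deleted exactly one edge leaving $\dagger$, so one of these $s$ edges still has its second half. The round therefore reveals an arc, and this arc ends at $\dagger$.
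\end{proof}

\section{Bad boxes and binary trees}\label{sec:boxes}

This section is deterministic: $\pi$, the cells and $\sigma$ are all fixed. Put $b=a^2/128$, and call a cell $v$ \textbf{damaged} if $h(v)\ge bK$.

A \textbf{tree of depth $k$} is a family of boxes obtained by starting from $\Lambda_k$, choosing two of its children, then two children of each of these, and so on down to level $0$. Its $L=2^k$ blocks are called \textbf{leaves}. There are at most $\lambda^{2dL}$ trees of depth $k$.

\begin{prop}\label{prop:tree}
There is a constant $C_0$ with the following property. If $\Lambda_0$ is bad, then there is a tree, say with $L$ leaves, for which one of the following holds.
\begin{enumerate}
\item At least $L/2$ leaves are irregular.
\item For every potential $u$, at least $bnL/4$ damaged cells $v$ in the leaves satisfy
\[
u(v)\le C_0\sqrt{\cE(u)/L}.
\]
\end{enumerate}
\end{prop}

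We will use two lemmas, one about blocks and one about larger boxes. Fix a potential $u$ and drop it from the notation for the energy. For a block $B$ with cells, let $m(B)$ be a median of the $n$ values of $u$ on these cells. For a block without cells, let $m(B)=0$. For a good $j$-box $Q$ with $j\ge1$, let $m(Q)$ be the average of $m$ over the good children of $Q$. Note that $m$ vanishes on boxes disjoint from $\Lambda$.

\begin{lem}\label{lem:blocks}
Let $B$ be a regular block.
\begin{enumerate}
\item If $B'$ is adjacent to $B$, and at least one of $B$ and $B'$ is light, then
\[
|m(B)-m(B')|^2\le(8/a)\,\cE_{B\cup B'}.
\]
\item If $B$ is not light, then at least $bn$ damaged cells $v$ of $B$ satisfy
\[
u(v)\le m(B)+\sqrt{\cE_B/(2b)}.
\]
\end{enumerate}
\end{lem}

The children of a box, or of two adjacent boxes, form a $d$-dimensional rectangular grid. Since $d\ge3$, such a grid stays connected when any two of its vertices are removed. In particular, the good children of a good box form a connected set. If $j\ge1$, $Q'$ is a good $j$-box and $Q$ is any adjacent $j$-box, consider the set of good children of $Q$ and $Q'$. We let $\cG(Q,Q')$ be its connected component containing the good children of $Q'$.

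\begin{lem}\label{lem:boxes}
Let $Q$ and $Q'$ be adjacent $j$-boxes, with $Q'$ good.
\begin{enumerate}
\item If $Q$ is also good, then $|m(Q)-m(Q')|^2\le(8/a)\,8^{-j}\,\cE_{Q\cup Q'}$.
\item If $j\ge1$ and $q\in\cG(Q,Q')$, then $|m(q)-m(Q')|^2\le C8^{-j}\,\cE_{Q\cup Q'}$.
\end{enumerate}
\end{lem}

We first deduce the proposition from the lemmas.

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Let $k\le J$ be the largest integer such that $\Lambda_k$ is bad. We construct a tree of depth $k$ consisting of bad boxes, and give each box $Q$ of the tree a \emph{companion} $Q'$, which is an adjacent good box of the same level. The construction will not depend on $u$.

As companion of $\Lambda_k$ take any adjacent child $\Lambda_k'$ of $\Lambda_{k+1}$. It is good, because $\Lambda_{k+1}$ is good and already has a bad child.

Suppose that a bad $j$-box $Q$ with $j\ge1$ has companion $Q'$. Every child of $Q$ or $Q'$ on the outer boundary of $\cG(Q,Q')$ is bad, and at most one of them lies in $Q'$. We claim that at least two of them lie in $Q$. Otherwise the outer boundary has at most two elements. Removing them leaves the grid connected, so $\cG(Q,Q')$ contains all the other children. Then $Q$ has at most one bad child, a contradiction. We add two of these bad children of $Q$ to the tree, and give each of them an adjacent member of $\cG(Q,Q')$ as companion. This completes the construction. Let $B_1,\dots,B_L$ be the leaves and $B_1',\dots,B_L'$ their companions.

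Now let $u$ be a potential. Apply Lemma~\ref{lem:boxes}(2) to each of the good boxes $\Lambda_{k+1},\dots,\Lambda_{J+1}$ and its good children. Apply Lemma~\ref{lem:boxes}(1) to $\Lambda_{J+1}$ and an adjacent box, on which $m=0$. Summing the resulting geometric series gives
\[
|m(\Lambda_k')|^2\le C8^{-k}\cE.
\]
For $0\le j\le k$, let $\phi_j\in\R^L$ be the vector whose $i$-th entry is $m(Q')$, where $Q$ is the $j$-box containing $B_i$. Then $\|\phi_k\|_2^2\le C4^{-k}\cE$. A $j$-box of the tree contains $2^j$ leaves, so for $1\le j\le k$, Lemma~\ref{lem:boxes}(2) gives
\[
\|\phi_{j-1}-\phi_j\|_2^2\le C2^j8^{-j}\sum_Q\cE_{Q\cup Q'}\le C4^{-j}\cE.
\]
Here $Q$ runs over the $j$-boxes of the tree, and we used that a site lies in at most $2d+1$ of the sets $Q\cup Q'$. By the triangle inequality,
\begin{equation}\label{eq:leaves}
\sum_{i=1}^Lm(B_i')^2=\|\phi_0\|_2^2\le C\cE.
\end{equation}

Suppose that (1) fails, so that more than $L/2$ leaves are regular. For a regular leaf put $t_i=m(B_i)+\sqrt{\cE_{B_i}/(2b)}$. Since $B_i'$ is light, Lemma~\ref{lem:blocks}(1) gives
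\[
t_i^2\le Cm(B_i')^2+C\cE_{B_i\cup B_i'}.
\]
By \eqref{eq:leaves} and the same overlap bound, $\sum_it_i^2\le C_0^2\cE/4$ for a suitable constant $C_0$. So at most $L/4$ regular leaves have $t_i>C_0\sqrt{\cE/L}$, and at least $L/4$ have $t_i\le C_0\sqrt{\cE/L}$. A regular leaf is not light, since it is bad. By Lemma~\ref{lem:blocks}(2), it contains at least $bn$ damaged cells with $u\le t_i$. This proves (2).
\end{proof}

We now prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
For (1), the definition of a median gives sets $A$ and $A'$, each of at least $n/2$ cells, in $B$ and $B'$ respectively, with $|u(v)-u(v')|\ge|m(B)-m(B')|$ for all $v\in A$ and $v'\in A'$. By \eqref{eq:regular} there are at least $aKn/4$ edges from $A$ to $A'$. At most $aKn/8$ of them are trapped, because one of the blocks is light. The others contribute at least $(a/8)|m(B)-m(B')|^2$ to $\cE_{B\cup B'}$.

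For (2), put $t=\sqrt{\cE_B/(2b)}$. Let $W$ be the set of cells of $B$ with $u\le m(B)+t$, and let $A$ be the set of remaining cells of $B$. We claim that
\begin{equation}\label{eq:W}
\sum_{v\in W}h(v)\ge2bKn.
\end{equation}
If $|A|\le an/16$, then the sum is at least $aKn/8-aKn/16\ge2bKn$, since $B$ is not light. Otherwise, let $A'\subseteq W$ be the set of cells of $B$ with $u\le m(B)$. Then $|A||A'|\ge an^2/32$, so \eqref{eq:regular} gives at least $a^2Kn/32=4bKn$ edges from $A$ to $A'$. Along each of them $u$ drops by more than $t$. By the choice of $t$, at most $2bKn$ of them are untrapped (none if $t=0$). The rest are trapped edges entering $W$, which proves \eqref{eq:W}.

The undamaged cells contribute at most $bKn$ to \eqref{eq:W}, and each damaged cell contributes at most $K$. So $W$ contains at least $bn$ damaged cells.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:boxes}]
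Let $j=0$. If both blocks are disjoint from $\Lambda$, then (1) is trivial. Otherwise one of them is regular and light, and (1) is Lemma~\ref{lem:blocks}(1).

Let $j\ge1$ and assume (1) at level $j-1$. Let $S$ be the sum of $|m(q)-m(q')|^2$ over unordered pairs of adjacent $q,q'\in\cG(Q,Q')$. Each child belongs to at most $2d$ pairs, so
\begin{equation}\label{eq:S}
S\le2d\,(8/a)\,8^{1-j}\,\cE_{Q\cup Q'}.
\end{equation}
The set $\cG(Q,Q')$ is connected and has at most $2\lambda^d$ elements. By the Cauchy--Schwarz inequality, the oscillation of $m$ on it is at most $\sqrt{2\lambda^dS}$. This gives (2), since $m(Q')$ is an average of values of $m$ on $\cG(Q,Q')$.

Suppose now that $Q$ is good too. Then $\cG(Q,Q')$ consists of all the children except at most two bad ones. For this computation, assign to a bad child the value of $m$ at its parent. Then $m(Q)$ and $m(Q')$ are averages over all their children, and the oscillation of $m$ is unchanged.

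Split the grid into $\lambda^{d-1}$ lines of length $2\lambda$ running from $Q$ to $Q'$. Then $|m(Q)-m(Q')|$ is at most the average over the lines of the oscillation of $m$ on the line. By Cauchy--Schwarz, the oscillations on the lines with no bad child sum to at most $\sqrt{2\lambda\cdot\lambda^{d-1}S}$. There are at most two other lines, and each has oscillation at most $\sqrt{2\lambda^dS}$. Hence
\[
|m(Q)-m(Q')|^2\le\Big(3\lambda^{1-d}\sqrt{2\lambda^dS}\Big)^2=18\lambda^{2-d}S.
\]
Since $d\ge3$, we have $288d\lambda^{2-d}\le1$, and (1) follows from \eqref{eq:S}.
\end{proof}

\section{The Peierls argument}\label{sec:peierls}

\begin{proof}[Proof of Theorem~\ref{t:good}]
Fix a tree with $L$ leaves. By Proposition~\ref{prop:cells}(2), the first alternative of Proposition~\ref{prop:tree} has probability at most $2^Lp^{L/2}$.

To bound the second alternative, condition on $\pi$ and the cells, and take $K>C_0^2$. For a set $D$ of cells in the leaves, let $\mathcal A_D$ be the event that the second alternative holds and that $D$ is the set of damaged cells in the leaves. Form a set $X$ by choosing one incoming edge at each cell of $D$, uniformly and independently of each other and of $\sigma$. Then $|X|=|D|\le nL$.

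On $\mathcal A_D$, all edges of $X$ are trapped with probability at least $b^{nL}$ over the choice of $X$. Also on $\mathcal A_D$, every potential $u$ with $\cE(u)\le|X|/(Kn)\le L/K$ is at most $C_0/\sqrt K$ at the heads of at least $bnL/4$ edges of $X$. Applying Proposition~\ref{prop:escape} to each value of $X$ and averaging, we obtain
\[
b^{nL}\,\P(\mathcal A_D)\le\big(C_0/\sqrt K\big)^{bnL/4}.
\]
There are at most $2^{nL}$ choices of $D$. We now fix $K$ so large that Proposition~\ref{prop:cells} applies and
\[
(2/b)\big(C_0/\sqrt K\big)^{b/4}\le1/2.
\]
Then the second alternative has probability at most $2^{-nL}$.

Summing over all trees and using Proposition~\ref{prop:tree}, we get
\[
\P(\Lambda_0\text{ is bad})\le\sum_{k\ge0}\Big(\big(2\lambda^{2d}\sqrt p\,\big)^{2^k}+\big(\lambda^{2d}2^{-n}\big)^{2^k}\Big).
\]
The right side does not depend on $J$. By Proposition~\ref{prop:cells}(3), it tends to zero as $\beta\to\infty$.
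\end{proof}

\section{Construction of the cells}\label{sec:construction}

In this section we prove Proposition~\ref{prop:cells}. Occasionally a short segment of the lattice is cut off from its surroundings and shuffled uniformly. We group the particles according to the first such event in which they take part.

\subsection{Mixers}
Partition $\Z^d$ into \textbf{tiles}, the segments $\{4Ki,\dots,4Ki+4K-1\}\times\{y\}$ with $i\in\Z$ and $y\in\Z^{d-1}$. For a tile $T$ and an integer $j\ge1$, let $\rho_{T,j}$ be the permutation of $T$ produced by the rings on edges inside $T$ during $(j-1,j]$.

The law $\nu$ of $\rho_{T,j}$ charges every permutation of $T$. So $\nu\ge\kappa_0/(4K)!$ for some $\kappa_0\in(0,1/4]$. Given the clocks, mark each pair $(T,j)$ independently with probability $\kappa_0/\big((4K)!\,\nu(\rho_{T,j})\big)$. Conditionally on the pair being marked, $\rho_{T,j}$ is uniform.

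We call $(T,j)$ a \textbf{mixer} if it is marked and no edge with exactly one end in $T$ rings during $(j-1,j]$. The probability $\kappa\in(0,1/4]$ of this event depends only on $K$ and $d$. Put $\tau=\lfloor1/(2\kappa)\rfloor$, so that $1/4\le\kappa\tau\le1/2$. From now on only mixers with $j\le\tau$ are considered.

A particle \textbf{meets} the mixer $(T,j)$ if it is in $T$ at time $j-1$, or equivalently at time $j$. It is \textbf{fresh} for this mixer if it meets it and has met no earlier mixer. A particle is fresh for at most one mixer.

Let $\ell$ be the largest multiple of $4K$ with $\ell^2\le\beta-\tau$, and let $n=\lfloor\ell^d/(60K)\rfloor$. For large $\beta$ we have $\ell^2\le\beta-\tau\le2\ell^2$ and $\ell^d\le61Kn$. Also $n\to\infty$ as $\beta\to\infty$.

Given a block $B$, consider the mixers $(T,j)$ with $T\subseteq B$ that have at least $K$ fresh particles which stayed in $B$ throughout $[0,j-1]$. If there are fewer than $n$ such mixers, then $B$ has no cells. Otherwise take the first $n$ of them, and for each one let the starting sites of the first $K$ such particles form a cell. Here ``first'' refers to lexicographic order. This defines a cell system. The cells of $B$ are determined by the clocks of the edges touching $B$ and the marks in $B$, up to time $\tau$.

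\subsection{Shuffling the cells}

\begin{proof}[Proof of Proposition~\ref{prop:cells}(1)]
Let $\cF$ be the sigma algebra generated by all the marks and all the rings, except for the rings inside $T$ during $(j-1,j]$ for each mixer $(T,j)$. Given $\cF$, the permutations $\rho_{T,j}$ of the mixers are independent and uniform, and they determine $\pi$. The path of each particle until it enters its first mixer is $\cF$-measurable, and so are the cells. We may sample $\sigma$ independently of the $\rho_{T,j}$ given $\cF$.

Suppose that the mixer $(T,j)$ produced the cell $v$. Let $\sigma_{T,j}$ be the permutation of $T$ that sends $\pi_{j-1}(x)$ to $\pi_{j-1}(\sigma(x))$ for $x\in v$, and fixes the other sites. It is a function of $\cF$ and $\sigma$. Hence replacing each such $\rho_{T,j}$ by $\rho_{T,j}\sigma_{T,j}$ does not change the conditional law of these permutations.

The replacement acts only at sites occupied by fresh particles that started in cells. So a particle that started in no cell moves as before. The particle from $x\in v$ moves as before up to time $j-1$, and at time $j$ it is at $\pi_j(\sigma(x))$. The original particle from $\sigma(x)$ is not fresh for any later mixer, so the new particle follows it from then on and ends at $\pi(\sigma(x))$. Thus the replacement turns $\pi$ into $\pi\sigma$.
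\end{proof}

\subsection{Regular blocks}
Let $P^U_t(x,y)$ be the transition kernel of the simple random walk that jumps at rate $1$ along each edge and is killed on leaving $U$. For a block $B$, let $B^*$ be the cube of $5^d$ blocks centred at $B$. We use the standard bound
\begin{equation}\label{eq:heat}
P^{B^*}_t(x,y)\ge c\ell^{-d}\qquad\text{for }x\in B,\ y\in B',\ \ell^2\le t\le2\ell^2,
\end{equation}
valid for large $\ell$ when $B'$ is equal or adjacent to $B$. The coordinates of the walk are independent, and in one dimension \eqref{eq:heat} follows from the reflection principle and the local central limit theorem. With this value of $c$ we set $a=\min\{c/61,1\}/4$. We also need the following claim.

\begin{claim}\label{claim:liggett}
Let $U\subset\Z^d$ be finite, let $S,F\subseteq U$ and let $t>0$. Let $Z$ be the number of particles that start in $S$, stay in $U$ up to time $t$, and are in $F$ at time $t$. Then $\E e^{-Z}\le e^{-\E Z/2}$.
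\end{claim}

\begin{proof}[Proof of Proposition~\ref{prop:cells}(2) and (3)]
Let $\cR_B$ be the event that the conditions of Definition~\ref{def:regular} hold for $B$ even when $e(A,A')$ counts only particles that stay in $B^*$ throughout $[0,\beta]$. On $\cR_B$ the block $B$ is regular. This event depends only on the clocks of the edges touching $B^*$ and the marks in $B^*$. So these events are independent for blocks whose indices are congruent modulo $6$. Among any $r$ blocks, at least $6^{-d}r$ lie in one congruence class, and therefore (2) holds with $p=\P(\cR_B^c)^{6^{-d}}$. It remains to show that $\P(\cR_B)\to1$ as $\beta\to\infty$ with $K$ fixed.

We first show that $B$ contains cells with probability tending to one. Fix a tile $T$ and $j\le\tau$, and trace backwards the particle found at a given site of $T$ at time $j-1$. In each earlier unit interval it meets a mixer with conditional probability $\kappa$. So it has met none with probability $(1-\kappa)^{j-1}\ge1/2$. The number of such particles in $T$ is at most $4K$ and has mean at least $2K$. It is therefore at least $K$ with probability at least $1/3$, independently of whether $(T,j)$ is a mixer.

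Thus the expected number of mixers on $T$ with at least $K$ fresh particles is at least $\kappa\tau/3\ge1/12$. The block $B$ consists of $\ell^d/(4K)$ tiles. By the ergodic theorem, with probability tending to one it contains at least $\ell^d/(50K)$ such mixers.

Let $N_B$ be the number of particles that cross the boundary of $B$ by time $\tau$. Each ring on a boundary edge moves two particles, so $\E N_B\le4d\tau\ell^{d-1}=o(n)$. Each of these particles disqualifies at most one mixer in the definition of the cells. Hence, with probability tending to one, $B$ and all adjacent blocks contain cells and $N_B\le n$.

Condition on the clocks and marks up to time $\tau$, and assume that this event holds. Fix $B'$, $A$ and $A'$ as in Definition~\ref{def:regular}, and put
\[
\mu=aK|A||A'|/n\ge a^2Kn/32.
\]
At least $K|A|-n$ particles start in the cells of $A$ and stay in $B$ up to time $\tau$. Let $Z$ count those among them that stay in $B^*$ up to time $\beta$ and end in a cell of $A'$. Each particle performs a simple random walk. By \eqref{eq:heat} and the bound $\ell^d\le61Kn$,
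\[
\E Z\ge(K|A|-n)\cdot4a|A'|/n\ge4\mu-n.
\]
If $K\ge80/a^2$, then $\mu\ge5n/2$. Claim~\ref{claim:liggett} and Markov's inequality give
\[
\P(Z<\mu)\le e^{\mu}\,\E e^{-Z}\le e^{n/2-\mu}\le e^{-2n}.
\]
There are at most $(2d+1)4^n$ choices of $B'$, $A$ and $A'$, and $4^ne^{-2n}\to0$. Hence $\P(\cR_B)\to1$.
\end{proof}

It remains to prove the claim.

\begin{proof}[Proof of Claim~\ref{claim:liggett}]
Let $\eta_s$ be the set of positions at time $s$ of the particles from $S$ that have not yet left $U$. This is a Markov chain on the subsets of $U$. Define
\[
f_s(x)=1-(1-e^{-1})\sum_{y\in F}P^U_s(x,y).
\]
This function is positive, equals $1$ outside $U$, and satisfies $\partial_sf_s(x)=\sum_{y\sim x}(f_s(y)-f_s(x))$ for $x\in U$.

We differentiate $\E\prod_{x\in\eta_s}f_{t-s}(x)$ in $s$. For an edge with exactly one end in $\eta_s$, the term from the generator cancels the term from the time derivative. For an edge with both ends in $\eta_s$, only the time derivative contributes. Therefore
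\[
\frac{d}{ds}\,\E\prod_{x\in\eta_s}f_{t-s}(x)=-\E\sum_{\substack{\{x,y\}\subseteq\eta_s\\ x\sim y}}\big(f_{t-s}(x)-f_{t-s}(y)\big)^2\prod_{z\in\eta_s\setminus\{x,y\}}f_{t-s}(z)\le0.
\]
Comparing $s=t$ with $s=0$ gives
\[
\E e^{-Z}\le\prod_{x\in S}f_t(x)\le\exp\big(-(1-e^{-1})\E Z\big)\le e^{-\E Z/2}.\qedhere
\]
\end{proof}

\end{document}
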